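\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bounded solutions of the Boltzmann equation]{Bounded solutions of the non-cutoff Boltzmann equation\\ do not blow up for energy-subcritical potentials}
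\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a classical solution of the spatially inhomogeneous non-cutoff Boltzmann equation which remains bounded keeps its polynomial decay in velocity, and can therefore be continued. In $\R^3$ this holds for all kinetic exponents $-3<\gamma<-1/3$, the whole range in which the energy is subcritical for the scaling that preserves the $L^\infty$ norm. On $\T^3$ it holds for $-3<\gamma<-4/3$. The criterion involves no velocity weight, no pointwise bound on hydrodynamic quantities and no lower bound. Global moments are propagated by compensated integrability. They are then turned into pointwise decay by a De Giorgi iteration in which the nonlocal error is a function of time and position alone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a continuation criterion for the non-cutoff Boltzmann equation in terms of the plain supremum of the solution. For a large range of soft potentials, we show that a singularity can form only if the distribution function itself becomes unbounded.

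Let $\Omega$ be $\R^3$ or $\T^3$. The unknown $f=f(t,x,v)\ge0$ solves
\begin{equation}\label{eq}
(\partial_t+v\cdot\nabla_x)f=Q(f,f)\quad\text{in }(0,T)\times\Omega\times\R^3,
\end{equation}
where
\[
Q(f,F)(v):=\int_{\R^3}\int_{\Sp}B\,\big(f(v_*')F(v')-f(v_*)F(v)\big)\dd\sigma\dd v_*,
\]
\[
z:=v-v_*,\qquad v':=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*':=\frac{v+v_*}2-\frac{|z|}2\sigma .
\]
With $\cos\theta:=\sigma\cdot z/|z|$, the kernel is $B=|z|^\gamma b(\theta)$. After the usual symmetrization, which leaves $Q(f,f)$ unchanged, $b$ vanishes for $\theta>\pi/2$. We assume that
\begin{equation}\label{kernel}
\Lambda^{-1}\theta^{-2-2s}\le b(\theta)\le\Lambda\theta^{-2-2s}\quad\text{for }0<\theta\le\pi/2,
\end{equation}
with $s\in(0,1)$, $\Lambda\geq1$ and $\gamma\in(-3,0]$. We write $\br v:=(1+|v|^2)^{1/2}$ and
\[
\|f\|_{L^\infty_m}:=\sup_{x,v}\br v^m|f|,\qquad
e_k(t,x):=\int_{\R^3}f\br v^k\dd v,\qquad M_k(t):=\int_\Omega e_k(t,x)\dd x .
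\]

\subsection{A short account of continuation criteria}
For $\gamma+2s\in[0,2]$, Imbert and Silvestre \cite{IS22} proved smoothness estimates for periodic solutions whose mass, energy and entropy densities are bounded above and whose mass density is bounded below. Henderson, Snelson and Tarfulea \cite{HST20} removed the entropy bound and the lower bound from the continuation problem. In \cite{HST25} they treated all soft potentials under weighted $L^\infty_{t,x}L^p_v$ bounds. For hard potentials, see \cite{FRW25}. In all these results some velocity integral of $f$ is assumed to be bounded at every point $(t,x)$.

Such integrals can diverge while $f$ stays bounded, because $f$ may spread to larger and larger velocities near one point. This is known as \emph{tail fattening}. It occurs in the imploding solutions constructed in \cite{BCG26} for the Landau equation with very hard potentials, $\gamma>\sqrt3$. It is also what any singularity modelled on the Euler equations would look like: transport of the specific entropy keeps the height of the local Maxwellian bounded; see \cite[Section~2]{GHS26}.

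The closest earlier result is due to Golding, Henderson and Silvestre. Let $\gamma\in(-3,0)$, and let $f$ be a solution of \eqref{eq} with a continuous datum in $L^\infty_m$, $m$ large, and with maximal interval of existence $[0,T)$. By \cite[Theorem~1.3]{GHS26},
\begin{equation}\label{GHS}
T<\infty\quad\Longrightarrow\quad\int_0^T\|f(t)\|_{L^\infty_{3+\gamma}}\dd t=\infty .
\end{equation}
The same statement holds for the Landau equation, where the Coulomb case $\gamma=-3$ is admissible and the weight disappears; see also \cite{GH25}. For the Boltzmann equation the weight is always present, so \eqref{GHS} restricts the speed of tail fattening without excluding it. For $\gamma<-1/3$, the analysis in \cite{GHS26} excludes hydrodynamic implosions that are radial, approximately self-similar and compatible with local conservation of mass and energy. It leaves open whether a bounded solution can blow up in some other way.

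The number $-1/3$ comes from scaling. If $f$ solves \eqref{eq} in $\R^3$, then so does
\[
f(\lambda^{-3-\gamma}t,\lambda^{-2-\gamma}x,\lambda v).
\]
This transformation preserves the supremum and multiplies the kinetic energy by $\lambda^{1+3\gamma}$. The energy is therefore subcritical at large velocities exactly when $\gamma<-1/3$.

\subsection{Main results}
Set
\begin{equation}\label{thresholds}
d_\Omega:=\begin{cases}1&\text{if }\Omega=\R^3,\\2&\text{if }\Omega=\T^3,\end{cases}
\qquad
\gamma_\Omega:=\frac23-d_\Omega=\begin{cases}-1/3&\text{if }\Omega=\R^3,\\-4/3&\text{if }\Omega=\T^3.\end{cases}
\end{equation}
Classical solutions are defined in Definition~\ref{def:sol}. They decay rapidly in $v$ at each time, with no control as $t\uparrow T$.

\begin{theorem}\label{thm:main}
Let $s\in(0,1)$, $-3<\gamma<\gamma_\Omega$ and $T<\infty$. Let $f$ be a classical solution of \eqref{eq} on $[0,T)$ such that $f\le K$. Then, for every $m>0$,
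\[
\sup_{0\le t<T}\|f(t)\|_{L^\infty_m}\le c .
\]
The constant $c$ depends only on $B$, $m$, $K$, $T$ and on upper bounds for $\|f(0)\|_{L^\infty_m}$ and $M_k(0)$, where $k\equiv k(\gamma,s,m)$.
\end{theorem}

Taking $m=3+\gamma$ and using \eqref{GHS}, we obtain the continuation criterion.

\begin{cor}\label{cor:cont}
Let $s\in(0,1)$ and $-3<\gamma<\gamma_\Omega$. Let $f$ be a classical solution of \eqref{eq} whose maximal interval of existence, in the sense of \cite{GHS26}, is $[0,T)$. If $T<\infty$, then
\[
\limsup_{t\uparrow T}\|f(t)\|_{L^\infty(\Omega\times\R^3)}=\infty .
\]
\end{cor}

Thus tail fattening with bounded $f$ is impossible in this range, whatever its rate or geometry. Finiteness of the integral in \eqref{GHS} forces $f$ to be bounded, by \cite[Theorem~1.1]{GHS26}, so for these solutions Corollary~\ref{cor:cont} contains the earlier criterion. For inverse power law interactions one has $\gamma=1-4s$, and the result covers $s>1/3$ in the whole space and $s>7/12$ on the torus.

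Theorem~\ref{thm:main} is the combination of two independent estimates. The first holds for all soft potentials.

\begin{theorem}\label{thm:point}
Let $s\in(0,1)$, $\gamma\in(-3,0]$, $T<\infty$ and $m>0$. There is $k\equiv k(\gamma,s,m)$ with the following property. If $f\le K$ is a classical solution on $[0,T)$ and $\sup_{t<T}M_k(t)<\infty$, then
\[
\sup_{0\le t<T}\|f(t)\|_{L^\infty_m}\le c,
\]
where $c$ depends only on $B$, $m$, $K$, $T$ and on upper bounds for $\|f(0)\|_{L^\infty_m}$ and $\sup_{t<T}M_k(t)$.
\end{theorem}

The main idea of the proof is taken from Anceschi, Palatucci and Piccinini \cite{APP}. For linear kinetic equations with uniformly elliptic nonlocal diffusion, they bound the exterior contribution by a function of $(t,x)$ times the indicator of a superlevel set. They control that indicator by Chebyshev's inequality on each velocity fibre, using two truncation levels. As a result, the tail needs only finite integrability in $(t,x)$. In our setting, the error produced by a polynomial barrier has the same form, with a local moment of $f$ in the role of the tail.

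The new difficulty is that \eqref{eq} has no a priori ellipticity, since vacuum is not excluded. Comparison with the fractional Kolmogorov equation, on which \cite{APP} relies, is therefore unavailable. We let the barrier grow in time so that it absorbs the error wherever the local moment is at most one. On each remaining fibre, $f$ has enough mass to produce diffusion. If the truncation has small mass on such a fibre, this diffusion gives a gain. The fibres on which the truncation has large mass are few by a dispersive estimate, which needs no ellipticity.

The second estimate supplies the moments.

\begin{theorem}\label{thm:mom}
Let $s\in(0,1)$, $-3<\gamma<\gamma_\Omega$ and $T<\infty$. If $f\le K$ is a classical solution on $[0,T)$, then for every $k>2$
\[
\sup_{0\le t<T}M_k(t)\le c,
\]
where $c$ depends only on $B$, $k$, $K$, $T$ and an upper bound for $M_k(0)$.
\end{theorem}

By the Povzner inequality, only collisions between particles of comparable speed increase $M_k$. Their effect is quadratic in the mass density of a dyadic velocity shell. We estimate this density in $L^2_{t,x}$ by applying Serre's compensated integrability \cite{Ser18,Ser19} to the shell alone. The shell obeys no conservation law, but its exchanges with other velocities are bounded by the Povzner dissipation.

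Several other ingredients are borrowed. Serre applied his inequality to the conservation laws of kinetic equations in \cite{Ser18}, and it was used to prove $L^\infty$ bounds for the Burgers equation in \cite{SS19}. For Povzner inequalities with superquadratic and subquadratic weights, see \cite{MW99}. Polynomial barriers and truncations for \eqref{eq} appear in \cite{IMS20,AMSY23}. The cross terms of a nonlocal truncation were exploited in \cite{CCV11} and, for \eqref{eq} at the $L^1$ level, in \cite{OS24}. Lemma~\ref{lem:escape} is a quantitative variant of the nondegeneracy argument in \cite{Sil16}.

\begin{rem}
We do not know whether the thresholds \eqref{thresholds} are optimal. The endpoint $\gamma=-1/3$ is not covered. The loss on the torus enters only through Lemma~\ref{lem:disp}, because a particle of speed $R$ crosses $\T^3$ about $R$ times per unit time.
\end{rem}

\subsection*{Outline of the paper}
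Section~\ref{sec:prelim} collects the facts we need about the collision operator and derives the dispersive estimate. Theorem~\ref{thm:point} is proved in Section~\ref{sec:point}. Section~\ref{sec:mom} contains the proofs of Theorems~\ref{thm:mom} and~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic tools}
We abbreviate $f_*=f(v_*)$, $\varphi'=\varphi(v')$, and so on. The notation $a\lesssim b$ means $a\le cb$, where $c$ may depend on $B$, $K$, $T$ and on the exponents in use. Further dependencies are stated where they occur. All estimates are made on $[0,T']$ with $T'<T$, and no constant depends on $T'$.

\begin{defn}\label{def:sol}
A classical solution on $[0,T)$ is a continuous function $f\ge0$ on $[0,T)\times\Omega\times\R^3$ such that:
\begin{enumerate}[(i)]
\item for $t>0$, the derivatives $\nabla_vf$, $D^2_vf$ and $(\partial_t+v\cdot\nabla_x)f$ exist and are continuous, and \eqref{eq} holds pointwise;
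\item $\sup_{t\le T'}\big(\|f(t)\|_{L^\infty_m}+M_m(t)\big)<\infty$ for every $T'<T$ and every $m\ge0$.
\end{enumerate}
\end{defn}

Property (ii) is used only to justify identities. For the local theory of \eqref{eq}, see \cite{HST25b}.

If $f\le K$, H\"older's inequality for the finite measure $\br v^{-4}\dd v$ gives
\begin{equation}\label{Lp}
\int_\Omega e_k(t,x)^p\dd x\lesssim M_{(k+4)p-4}(t)\qquad\text{for }k\ge0,\ p\ge1 .
\end{equation}

\subsection{The collision operator}
Fix $v$ and write $v'=v+h$, $v_*'=v+w$. Then $h\perp w$, $|h|=|z|\sin(\theta/2)$ and $|w|=|z|\cos(\theta/2)$. Carleman's change of variables \cite[Appendix~A]{Sil16} reads
\begin{equation}\label{carleman}
\iint\Phi\dd\sigma\dd v_*=4\int_{\R^3}\int_{w\perp h}\frac{\Phi}{|h||z|}\dd w\dd h=4\int_{\R^3}\int_{h\perp w}\frac{\Phi}{|w||z|}\dd h\dd w .
\end{equation}
The cancellation lemma \cite{ADVW00} states that $\iint B(f_*'-f_*)\dd\sigma\dd v_*=c_B\,f*|\cdot|^\gamma$, with $0\le c_B<\infty$. Consequently,
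\begin{equation}\label{split}
Q(f,F)(v)=\int_{\R^3}f(v+w)\ {\rm p.v.}\!\int_{h\perp w}\big(F(v+h)-F(v)\big)a(|h|,|w|)\dd h\dd w+c_BF(v)\,(f*|\cdot|^\gamma)(v),
\end{equation}
where
\[
0\le a(|h|,|w|)\lesssim|w|^{\gamma+2s}|h|^{-2-2s}\one_{\{|h|\le|w|\}}.
\]
Let $Q_\eps$ be the operator with kernel $B_\eps:=B\one_{\{\theta>\eps\}}$. Since $a$ is even in $h$, formula \eqref{split} shows that $Q_\eps(f,F)\to Q(f,F)$ locally uniformly, whenever $F$ is bounded and $C^2$ in $v$.

For a test function $\varphi=\varphi(v)$, set
\[
\Cc\varphi(v,v_*):=\int_{\Sp}b(\theta)\big(\varphi'+\varphi_*'-\varphi-\varphi_*\big)\dd\sigma ,
\]
where one integrates first over the circles $\{\theta=\text{const}\}$. Let $\mathcal B$ be the closed ball with diameter $[v,v_*]$; it contains $v'$ and $v'_*$. We have $v_*'-v_*=-(v'-v)$, and the mean of $v'-v$ over such a circle is $-z\sin^2(\theta/2)$. By Taylor's formula, for $\kappa\in(1,2]$, the mean of $\varphi'+\varphi_*'-\varphi-\varphi_*$ over the circle is at most $c\,\theta^\kappa|z|^\kappa[\nabla\varphi]_{C^{0,\kappa-1}(\mathcal B)}$ in absolute value. Hence
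\begin{equation}\label{taylor}
|\Cc\varphi|\lesssim|z|^\kappa[\nabla\varphi]_{C^{0,\kappa-1}(\mathcal B)}\qquad\text{if }\max\{1,2s\}<\kappa\le2 .
\end{equation}

A classical solution satisfies, in the sense of distributions,
\begin{equation}\label{weak}
\partial_t\int f\varphi\dd v+{\rm div}_x\int vf\varphi\dd v=\frac12\iint ff_*|z|^\gamma\,\Cc\varphi\dd v_*\dd v .
\end{equation}
For $\varphi\in C_c^2$ this is the limit of the usual identity for $Q_\eps$. By \eqref{taylor} and Definition~\ref{def:sol}\,(ii), it extends to functions $\varphi\in C^2$ whose derivatives grow polynomially, and it can be integrated over $\Omega$. In particular, $M_2(t)$ is constant.

\subsection{Auxiliary results}
We use the following inequality in four variables.

\begin{theorem}[Serre \cite{Ser18,Ser19}]\label{thm:serre}
Let $\mathsf A\in L^1(\R^4)$ take values in the symmetric positive semidefinite $4\times4$ matrices. If its row-wise divergence is a finite measure, then
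\[
\int_{\R^4}(\det\mathsf A)^{1/3}\le c\,\|{\rm Div}\,\mathsf A\|_{\mathcal M}^{4/3},
\]
where $c$ is an absolute constant and $\|\cdot\|_{\mathcal M}$ is the total variation.
\end{theorem}

It yields a gain of integrability in $(t,x)$ for velocity averages of bounded functions.

\begin{lemma}\label{lem:disp}
Let $R\ge1$, let $I$ be an interval of length at most $T$, and let $0\le g\le K$ on $I\times\Omega\times\R^3$. Assume that
\[
\partial_t\int g\varphi\dd v+{\rm div}_x\int vg\varphi\dd v=S_\varphi\qquad\text{for }\varphi\in\{1,v_1/R,v_2/R,v_3/R\},
\]
and that
\[
\Gamma:=\sup_{t\in I}\iint g\br{v/R}^2\dd v\dd x+\sum_\varphi\|S_\varphi\|_{L^1(I\times\Omega)}<\infty .
\]
Then
\begin{equation}\label{disp}
\int_I\int_\Omega\Big(\int g\dd v\Big)^2\dd x\dd t\lesssim R^{d_\Omega}\,\Gamma^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho:=\int g\dd v$ and $\mathsf A:=\int(1,v/R)\otimes(1,v/R)\,g\dd v$. Where $\rho>0$, let $u:=\rho^{-1}\int vg\dd v$ and $P:=\int(v-u)\otimes(v-u)\,g\dd v$. Then $\det\mathsf A=R^{-6}\rho\det P$.

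After a volume-preserving affine change of $v$, we may assume that $u=0$ and $P=p\,{\rm Id}$. For every $r>0$ we then have $\rho\le cKr^3+3pr^{-2}$, and optimizing in $r$ gives $p\gtrsim\rho^{5/3}$. Therefore
\begin{equation}\label{det}
(\det\mathsf A)^{1/3}\gtrsim R^{-2}\rho^2 .
\end{equation}

Use the time variable $\tau=Rt$. The components of ${\rm Div}_{\tau,x}\mathsf A$ are the functions $S_\varphi/R$, whose norms in $L^1({\rm d}\tau\dd x)$ are at most $\Gamma$.

Suppose that $\Omega=\R^3$. Multiply $\mathsf A$ by cut-offs $\zeta(\tau)$ that increase to the indicator of the time interval and satisfy $\|\zeta'\|_{L^1}\le2$. This adds at most $c\Gamma$ to the total variation of the divergence. Theorem~\ref{thm:serre} and \eqref{det} give $R^{-2}\iint\rho^2\dd\tau\dd x\lesssim\Gamma^{4/3}$, which is \eqref{disp}.

Suppose that $\Omega=\T^3$. Divide the time interval into at most $RT+1$ pieces of length at most one in $\tau$. On each piece, multiply also by a fixed nonnegative $\chi\in C_c^\infty(\R^3)$ equal to one on the unit cube. The term $\mathsf A\nabla\chi$ has $L^1$ norm at most $c\Gamma$. Thus each piece contributes at most $cR\,\Gamma^{4/3}$ to the left-hand side of \eqref{disp}, and we sum over the pieces.
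\end{proof}

\section{Pointwise decay estimates}\label{sec:point}

In this section $\gamma\in(-3,0]$, $m>0$ is fixed, and $f\le K$ is a classical solution. We write
\[
\mu(v):=\br v^{-m},\qquad E(t,x):=e_{m+2}(t,x),\qquad H:=\{(t,x)\in(0,T')\times\Omega:\ E>1\}.
\]

\subsection{The level set estimate}
The error produced by the barrier $\mu$ is controlled by a function of $(t,x)$.

\begin{lemma}\label{lem:barrier}
There is $c_1\equiv c_1(B,m,K)>0$ such that $Q(f,\mu)\le c_1(1+E)\mu$.
\end{lemma}

\begin{proof}
We use \eqref{split}. The last term there is at most $c(1+E)\mu$, because $f\le K$ and $-3<\gamma\le0$. We split the inner integral at $|h|=\br v/2$, and note that $|w|\le2\br v\br{v+w}$.

For $|h|\le\br v/2$ we have $|\mu(v+h)+\mu(v-h)-2\mu(v)|\lesssim\mu(v)\br v^{-2}|h|^2$. This region contributes at most
\[
c\,\mu(v)\int f(v+w)|w|^{\gamma+2s}\br v^{-2s}\dd w\lesssim\mu(v)\Big(K\int_{|w|\le1}|w|^\gamma\dd w+e_{2s}\Big).
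\]

If $|h|>\br v/2$ and $a(|h|,|w|)\ne0$, then $|w|>1/2$. Conservation of energy in a collision gives $\br v\le\br{v+h}\br{v+w}$, so $\mu(v+h)\le\mu(v)\br{v+w}^m$. This region contributes at most
\[
c\,\mu(v)\int_{|w|>1/2}f(v+w)\br{v+w}^m|w|^{\gamma+2s}\br v^{-2s}\dd w\lesssim\mu(v)\,e_{m+2s}.\qedhere
\]
\end{proof}

For $\lambda\ge\max\{1,\|f(0)\|_{L^\infty_m}\}$, define
\[
F_\lambda:=f-\lambda e^{2c_1t}\mu,\qquad G_\lambda:=(F_\lambda)_+,\qquad A_\lambda(t,x):=\{v:F_\lambda(t,x,v)>0\}.
\]
The quantity to be iterated is
\begin{equation}\label{Z}
Z(\lambda):=\iint_HE(t,x)\int_{A_\lambda(t,x)}f\br v^2\dd v\dd x\dd t .
\end{equation}
It is finite and nonincreasing in $\lambda$. For a measurable set $A\subset\R^3$, we also introduce the rate of jumps from $v$ to the complement of $A$,
\[
\nu_A(t,x,v):=\iint Bf_*\one_{\{v'\notin A\}}\dd\sigma\dd v_* .
\]

\begin{prop}\label{prop:level}
With constants independent of $\lambda$,
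\begin{equation}\label{energy}
\sup_{t\le T'}\iint G_\lambda\br v^2\dd v\dd x+\int_0^{T'}\!\!\iint G_\lambda\,\nu_{A_\lambda}\dd v\dd x\dd t\lesssim Z(\lambda),
\end{equation}
\begin{equation}\label{gain}
\int_0^{T'}\!\!\int_\Omega\Big(\int G_\lambda\dd v\Big)^2\dd x\dd t\lesssim Z(\lambda)^{4/3}.
\end{equation}
\end{prop}

\begin{proof}
We drop the index $\lambda$. By Definition~\ref{def:sol}\,(ii), the sets $A(t,x)$ lie in a fixed ball for $t\le T'$. Also, $G(0)=0$ and $0\le G\le f\one_A$.

\smallskip
\emph{Step 1: the equation of the truncation.}
The chain rule along characteristics gives
\[
(\partial_t+v\cdot\nabla_x)G=\one_AQ(f,F)+S,\qquad S:=\one_A\,\lambda e^{2c_1t}\big(Q(f,\mu)-2c_1\mu\big).
\]
Since $\lambda e^{2c_1t}\mu<f$ on $A$, Lemma~\ref{lem:barrier} implies
\begin{equation}\label{source}
S_+\le c_1\,E\,\one_H(t,x)\,f\,\one_{A}(v).
\end{equation}

Let $\varphi\in\{1,v_1,v_2,v_3,\br v^2\}$. Exchanging pre- and post-collisional variables and writing $F=G-F_-$, we get
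\begin{align*}
\int\one_A\varphi\,Q_\eps(f,F)\dd v&=\iiint B_\eps f_*F\big(\one_A(v')\varphi'-\one_A(v)\varphi\big)\dd\sigma\dd v_*\dd v\\
&=\iiint B_\eps f_*G(\varphi'-\varphi)-\iiint B_\eps f_*\varphi'\big(G\one_{\{v'\notin A\}}+F_-\one_{\{v'\in A\}}\big)\\
&=:\Ic_\eps[\varphi]-\Jc_\eps[\varphi].
\end{align*}
All these integrals converge absolutely, because $F$ and $A$ are bounded.

Averaging over circles, as in the proof of \eqref{taylor}, gives
\[
\Big|\int b\one_{\{\theta>\eps\}}(\varphi'-\varphi)\dd\sigma\Big|\lesssim|z|\br v+|z|^2.
\]
Hence $\Ic_\eps[\varphi]$ has a limit $\Ic[\varphi]$ as $\eps\to0$, and
\begin{equation}\label{Ibound}
|\Ic[\varphi]|\lesssim(1+E)\int G\br v^2\dd v\lesssim\int G\br v^2\dd v+E\one_H\int_Af\br v^2\dd v .
\end{equation}
The left-hand side of the preceding identity converges as well. By monotone convergence, $\Jc_\eps[\br v^2]$ therefore has a finite limit $\Jc[\br v^2]$. By dominated convergence, the other limits $\Jc[\varphi]$ exist, and
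\begin{equation}\label{Jbound}
|\Jc[\varphi]|\le\Jc[\br v^2],\qquad\int G\,\nu_A\dd v\le\Jc[\br v^2].
\end{equation}
We conclude that
\begin{equation}\label{balance}
\partial_t\int G\varphi\dd v+{\rm div}_x\int vG\varphi\dd v=\Ic[\varphi]-\Jc[\varphi]+\int S\varphi\dd v .
\end{equation}

\smallskip
\emph{Step 2: proof of \eqref{energy}.}
Integrate \eqref{balance} with $\varphi=\br v^2$ over $(0,t)\times\Omega$. In $\R^3$ we first insert a spatial cut-off; its error vanishes in the limit because $M_3$ is bounded on $[0,T']$. By \eqref{source} and \eqref{Ibound},
\[
\iint G(t)\br v^2+\int_0^t\!\!\int_\Omega\Big(\Jc[\br v^2]+\int S_-\br v^2\dd v\Big)\le c\int_0^t\!\!\iint G\br v^2+cZ(\lambda).
\]
Gronwall's lemma bounds the left-hand side by $cZ(\lambda)$. Together with \eqref{Jbound}, this proves \eqref{energy}.

\smallskip
\emph{Step 3: proof of \eqref{gain}.}
By Step 2 and \eqref{source}--\eqref{Jbound}, the right-hand side of \eqref{balance} has norm at most $cZ(\lambda)$ in $L^1((0,T')\times\Omega)$, for each of the five test functions. We apply Lemma~\ref{lem:disp} to $g=G$ with $R=1$.
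\end{proof}

\subsection{Diffusion on the fibres over $H$}
The error \eqref{source} is supported over $H$. On those fibres, particles leave every small set at a high rate.

\begin{lemma}\label{lem:escape}
There is $\vartheta\equiv\vartheta(m)>0$ with the following property. Let $(t,x)\in H$, $e_{m+3}(t,x)\le N$ and $\br v\le N$. If $\alpha>0$ and $|A\cap B_1(v)|\le\alpha$, then
\begin{equation}\label{escape}
1\lesssim N^\vartheta\alpha^{2s/3}\big(1+\nu_A(t,x,v)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\int_{\br{v_*}>2N}f_*\br{v_*}^{m+2}\dd v_*\le1/2$. Since $E>1$, the mass of $f$ in $\{\br{v_*}\le2N\}$ is at least $\frac12(2N)^{-m-2}$. As $f\le K$, we can choose $r_0=cN^{-(m+2)/3}\le1$ so that at least half of this amount lies in
\[
W:=\{v_*:\ \br{v_*}\le2N,\ |v-v_*|\ge r_0\}.
\]
On $W$ we have $r_0\le|z|\le3N$. For $0<r\le r_0/2$, let
\[
\Sigma:=\{(v_*,\sigma):\ v_*\in W,\ r/2\le|v'-v|\le r\}.
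\]
For each $v_*\in W$, the admissible directions $\sigma$ have area $3\pi r^2/|z|^2$ and satisfy $\theta\le\pi/3$. Therefore
\[
\iint_\Sigma f_*\dd\sigma\dd v_*\gtrsim N^{-m-4}r^2 .
\]
On the other hand, \eqref{carleman} and $|w|\le|z|\le3N$ give
\[
\iint_\Sigma f_*\one_{\{v'\in A\}}\dd\sigma\dd v_*\lesssim\frac{\alpha}{r}\int_{\{w\in\R^2:\,|w|\le3N\}}\frac{{\rm d}w}{|w|}\lesssim\frac{N\alpha}r .
\]

Choose $r$ by $r^3=c_2N^{m+5}\alpha$, with $c_2$ large. If $r>r_0/2$, then $\alpha\gtrsim N^{-2m-7}$ and \eqref{escape} holds trivially. Otherwise the two estimates show that
\[
\iint_\Sigma f_*\one_{\{v'\notin A\}}\dd\sigma\dd v_*\gtrsim N^{-m-4}r^2 .
\]
On $\Sigma$, by \eqref{kernel} and $-1<\gamma+2+2s<4$,
\[
B\gtrsim|z|^{\gamma+2+2s}r^{-2-2s}\gtrsim\min\{r_0^4,N^{-1}\}\,r^{-2-2s}.
\]
Thus $\nu_A$ is bounded below by $cr^{-2s}$ times a fixed negative power of $N$. Inserting the value of $r$ gives \eqref{escape}.
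\end{proof}

\subsection{Proof of Theorem~\ref{thm:point}}
In this proof, constants may also depend on an upper bound for $\sup_{t<T}M_k(t)$. Only finitely many moments are used, and this determines $k$. Let $L\ge\max\{1,\|f(0)\|_{L^\infty_m}\}$. No constant depends on $L$.

Fix $L\le\lambda<\lambda'\le2L$, and set
\[
\hat\lambda:=\frac{\lambda+\lambda'}2,\qquad\delta:=\frac{\lambda'-\lambda}L,\qquad y(t,x):=\int G_\lambda\dd v .
\]

\smallskip
\emph{Step 1: Chebyshev's inequality on the fibres.}
On $A_{\lambda'}$ we have $G_{\hat\lambda}\ge(1-\hat\lambda/\lambda')f\ge\delta f/4$. On $A_{\hat\lambda}$ we have $G_\lambda\ge\delta\mu/2$. Hence, for $N\ge1$,
\begin{equation}\label{cheb}
f\one_{A_{\lambda'}}\le\frac4\delta\,G_{\hat\lambda},\qquad\quad
|A_{\hat\lambda}(t,x)\cap B_1(v)|\le\frac{2(2N)^m}\delta\,y(t,x)\quad\text{if }\br v\le N .
\end{equation}

\smallskip
\emph{Step 2: removing large weights.}
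Let $H_N:=H\cap\{e_{m+3}\le N\}$. For every $q>0$, by \eqref{Lp},
\[
\int_0^{T'}\!\!\iint Ef\br v^2\big(\one_{\{\br v>N\}}+\one_{\{e_{m+3}>N\}}\big)\le N^{-q}\int_0^{T'}\!\!\int_\Omega E\big(e_{q+2}+e_{m+3}^q\,e_2\big)\le c_qN^{-q}.
\]
Since $E\le N$ on $H_N$, the first inequality in \eqref{cheb} yields
\begin{equation}\label{cut}
Z(\lambda')\le\frac{4N^3}\delta\iint_{H_N}\int_{\br v\le N}G_{\hat\lambda}\dd v\dd x\dd t+c_qN^{-q}.
\end{equation}

\smallskip
\emph{Step 3: the two kinds of fibres.}
Let $\eta>0$. Since $G_{\hat\lambda}\le G_\lambda$, estimate \eqref{gain} gives
\[
\iint_{\{y\ge\eta\}}\int G_{\hat\lambda}\le\frac1\eta\iint y^2\lesssim\frac{Z(\lambda)^{4/3}}\eta .
\]
On $H_N\cap\{y<\eta\}$ we apply Lemma~\ref{lem:escape} with $A=A_{\hat\lambda}$ and $\alpha=2(2N)^m\eta/\delta$, as \eqref{cheb} allows. Using \eqref{energy} at the level $\hat\lambda$, we find
\[
\iint_{H_N\cap\{y<\eta\}}\int_{\br v\le N}G_{\hat\lambda}\lesssim\frac{N^{\vartheta+m}\eta^{2s/3}}\delta\int_0^{T'}\!\!\iint G_{\hat\lambda}\big(1+\nu_{A_{\hat\lambda}}\big)\lesssim\frac{N^{\vartheta+m}\eta^{2s/3}}\delta\,Z(\lambda).
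\]
With $\beta:=\vartheta+m+3$, inequality \eqref{cut} becomes
\[
Z(\lambda')\lesssim\frac{N^\beta}{\delta^2}\Big(\frac{Z(\lambda)^{4/3}}\eta+\eta^{2s/3}Z(\lambda)\Big)+c_qN^{-q}.
\]
If $0<Z(\lambda)\le1$, we take $\eta:=Z(\lambda)^{1/6}$, $N:=Z(\lambda)^{-s/(18\beta)}$ and $q:=36\beta/s$. This gives
\begin{equation}\label{rec}
Z(\lambda')\le c\,\delta^{-2}Z(\lambda)^{1+s/18}.
\end{equation}
If $Z(\lambda)=0$, then \eqref{rec} holds by monotonicity.

\smallskip
\emph{Step 4: iteration.}
Let $\lambda_j:=L(2-2^{-j})$ and $Z_j:=Z(\lambda_j)$. If $Z_0\le1$, then $Z_{j+1}\le c\,4^jZ_j^{1+s/18}$ for all $j\geq0$. By the standard lemma on fast geometric convergence, $Z_j\to0$ provided that $Z_0\le\eps_0$, where $\eps_0\in(0,1]$ depends only on $c$ and $s$.

Since $f\le K$, the set $A_L$ is contained in $\{\br v^m>L/K\}$. By \eqref{Lp},
\[
Z_0\le(K/L)^{1/m}\int_0^{T'}\!\!\int_\Omega E\,e_3\lesssim L^{-1/m}.
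\]
We fix $L$ so large that $Z_0\le\eps_0$. Then $Z(2L)=0$, and \eqref{energy} shows that $G_{2L}=0$. In other words, $f\le2Le^{2c_1T}\br v^{-m}$ on $[0,T']$. Since $L$ does not depend on $T'$, the proof is complete.\hfill$\square$

\section{Propagation of moments}\label{sec:mom}

In this section $f\le K$ is again a classical solution. We write
\[
\omega:=\max\{\br v,\br{v_*}\},\qquad\bar\gamma:=\max\{\gamma,-2\},\qquad k_*:=\max\{1,2s\}.
\]
For $R\in\{1,2,4,\dots\}$, the mass density of a velocity shell is
\[
\rho_R(t,x):=\int_{R\le\br v<2R}f\dd v .
\]
For a compact interval $I\subset[0,T)$, set
\[
\Dc_k(I):=\int_I\int_\Omega\iint ff_*|z|^{\gamma+2}\omega^{k-2}\dd v_*\dd v\dd x\dd t,\qquad X_k(I):=\sup_IM_k+\Dc_k(I).
\]
Both quantities are finite by Definition~\ref{def:sol}\,(ii). We shall use that every $\xi\in\mathcal B$ satisfies
\begin{equation}\label{ball}
|\xi|\le\sqrt2\,\omega,\qquad|\br\xi-\omega|\le|z|\le2\omega .
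\end{equation}

\subsection{The Povzner inequality}
Collisions between particles of very different speeds have a definite sign, both for $k>2$ and for $k<2$.

\begin{lemma}\label{lem:povzner}
Let $k>k_*$, $k\ne2$, and $\varphi_k:=\br v^k$. There is $\eps_k\in(0,1)$ such that
\begin{enumerate}[(i)]
\item $|\Cc\varphi_k|\lesssim|z|^2\omega^{k-2}$ for all $v\neq v_*$;
\item ${\rm sign}(2-k)\,\Cc\varphi_k\gtrsim|z|^2\omega^{k-2}$ if $\min\{\br v,\br{v_*}\}\le\eps_k\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|z|\le\omega/4$, then $|D^2\varphi_k|\lesssim\omega^{k-2}$ on $\mathcal B$ by \eqref{ball}, and (i) follows from \eqref{taylor} with $\kappa=2$.

For the rest, let $\psi_\delta(\xi):=(\delta^2+|\xi|^2)^{k/2}$. By homogeneity,
\[
\Cc\varphi_k(v,v_*)=\omega^k\,\Cc\psi_{1/\omega}(v/\omega,v_*/\omega).
\]
With $\kappa:=\min\{k,2\}$, the gradients $\nabla\psi_\delta$ are bounded in $C^{0,\kappa-1}(B_2)$ uniformly in $\delta\in[0,1]$. By the bound preceding \eqref{taylor} and dominated convergence, the function $(\delta,\xi,\xi_*)\mapsto\Cc\psi_\delta(\xi,\xi_*)$ is bounded and continuous on the set where $\delta\in[0,1]$, $|\xi|,|\xi_*|\le1$ and $\xi\ne\xi_*$. Boundedness gives (i) when $|z|>\omega/4$.

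For $\delta=0$, $\xi_*=0$ and $|\xi|=1$, the value of this function is
\[
\int_{\Sp}b(\theta)\big(\cos^k(\theta/2)+\sin^k(\theta/2)-1\big)\dd\sigma ,
\]
which is nonzero and has the sign of $2-k$. If $\br{v_*}\le\eps\omega$, then $(1/\omega,v/\omega,v_*/\omega)$ is within distance $c\eps$ of such a point. Assertion (ii) follows from continuity, the symmetry in $v$ and $v_*$, and $|z|\le2\omega$.
\end{proof}

\begin{prop}\label{prop:mom}
Let $k>k_*$, $k\ne2$, and $I=[t_1,t_2]\subset[0,T)$. Then
\begin{equation}\label{momineq}
X_k(I)\lesssim M_2(0)+M_k(t_1)+\sup_IM_{k-2}+\sum_RR^{k+\bar\gamma}\int_I\int_\Omega\rho_R^2\dd x\dd t .
\end{equation}
\end{prop}

\begin{proof}
Let $\Dc_k'(I)$ be the part of $\Dc_k(I)$ in which $\min\{\br v,\br{v_*}\}>\eps_k\omega$. Integrate \eqref{weak} with $\varphi=\varphi_k$ and apply Lemma~\ref{lem:povzner}. For $k>2$ this gives
\[
X_k(I)\lesssim M_k(t_1)+\Dc_k'(I).
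\]
For $k<2$ it gives $\Dc_k(I)\lesssim M_k(t_2)+\Dc_k'(I)$, and in this case $\sup_IM_k\le M_2(0)$.

It remains to estimate $\Dc_k'(I)$. We have
\[
|z|^{\gamma+2}\lesssim\omega^{\bar\gamma+2}+|z|^{\gamma+2}\one_{\{|z|\le1\}}.
\]
Since $f_*\le K$ and $\omega$ is comparable to $\br v$, the second term contributes at most $c\sup_IM_{k-2}$. The first term couples each shell $R$ with boundedly many shells $R'$ of comparable radius. The inequality $2\rho_R\rho_{R'}\le\rho_R^2+\rho_{R'}^2$ then gives the sum in \eqref{momineq}.
\end{proof}

\subsection{Gain of integrability on velocity shells}

\begin{prop}\label{prop:shell}
Let $k>k_*$ and $R\ge2$. For every compact interval $I\subset[0,T)$,
\begin{equation}\label{shell}
\int_I\int_\Omega\rho_R^2\dd x\dd t\lesssim R^{d_\Omega-4k/3}X_k(I)^{4/3}.
\end{equation}
\end{prop}

\begin{proof}
Fix a smooth $\chi$ with $0\le\chi\le1$, equal to one on $\{1/2\le|v|\le2\}$ and supported in $\{1/4\le|v|\le4\}$. Let $g:=f\chi(v/R)$. Then $\rho_R\le\int g\dd v$ and
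\[
\iint g\br{v/R}^2\dd v\dd x\lesssim R^{-k}M_k .
\]
The balance laws of $g$ required in Lemma~\ref{lem:disp} are given by \eqref{weak} with the test functions $\psi_R:=\psi(\cdot/R)$, where $\psi\in\{\chi,v_1\chi,v_2\chi,v_3\chi\}$. We claim that
\begin{equation}\label{flux}
|\Cc\psi_R|\lesssim R^{-k}|z|^2\omega^{k-2}.
\end{equation}
We may assume that $\mathcal B$ meets the support of $\psi_R$. Then $\omega\gtrsim R$ by \eqref{ball}.

If $|z|\le\omega/4$, then \eqref{ball} also gives $\omega\lesssim R$. In this case \eqref{taylor} with $\kappa=2$ yields $|\Cc\psi_R|\lesssim|z|^2R^{-2}$, which implies \eqref{flux}. If $|z|>\omega/4$, we use \eqref{taylor} with $\kappa=\min\{k,2\}$ and obtain
\[
|\Cc\psi_R|\lesssim(\omega/R)^\kappa\lesssim(\omega/R)^k\lesssim R^{-k}|z|^2\omega^{k-2}.
\]
This proves the claim.

By \eqref{flux}, the sources in Lemma~\ref{lem:disp} have $L^1$ norm at most $cR^{-k}\Dc_k(I)$. Hence $\Gamma\lesssim R^{-k}X_k(I)$, and \eqref{shell} follows from \eqref{disp}.
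\end{proof}

\subsection{Proofs of Theorems~\ref{thm:mom} and~\ref{thm:main}}
We now let constants depend also on an upper bound for $M_2(0)$. The assumption $\gamma<\gamma_\Omega$ gives $3(\bar\gamma+d_\Omega)<2$. We can therefore fix $k_0$ with
\[
\max\{k_*,\,3(\bar\gamma+d_\Omega)\}<k_0<2,\qquad\text{and set}\qquad\eta_0:=\frac{k_0}3-\bar\gamma-d_\Omega>0 .
\]

\smallskip
\emph{Step 1: a subquadratic weight.}
Fix $t_1\in[0,T)$ and let $Y(t):=M_2(0)+\Dc_{k_0}([t_1,t])$. This function is continuous, and $X_{k_0}([t_1,t])\le Y(t)$.

We apply \eqref{momineq} with $k=k_0$ and split the sum at a radius $R_1\ge2$. For $R\le R_1$ we use $\rho_R\lesssim R^3$, $k_0+\bar\gamma\le2$ and $M_0\le M_2$. For $R>R_1$ we use \eqref{shell}, noting that $k_0+\bar\gamma+d_\Omega-4k_0/3=-\eta_0$. We obtain
\[
Y(t)\le c_0\Big(1+R_1^5(t-t_1)+R_1^{-\eta_0}Y(t)^{4/3}\Big),
\]
where $c_0\ge M_2(0)$ is independent of $t_1$, $t$ and $R_1$.

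Choose $R_1$ so that $R_1^{-\eta_0}(4c_0)^{4/3}\le1$. For $t-t_1\le R_1^{-5}$, the bound $Y(t)\le4c_0$ then implies $Y(t)\le3c_0$. Since $Y(t_1)\le c_0$, continuity gives $Y(t)\le3c_0$ for all such $t<T$. The length $R_1^{-5}$ does not depend on $t_1$, because the energy is conserved. Covering $[0,T']$ by intervals of this length, we conclude that
\begin{equation}\label{start}
X_{k_0}([0,T'])\le3c_0\,(TR_1^5+1).
\end{equation}

\smallskip
\emph{Step 2: raising the exponent.}
Let $I=[0,T']$, and suppose that $k_0\le k<k'\le k+\min\{1,\eta_0/2\}$ with $k'\ne2$. Then $M_{k'-2}\le M_k$, and
\[
k'+\bar\gamma+d_\Omega-\frac{4k}3=(k'-k)-\Big(\frac k3-\bar\gamma-d_\Omega\Big)\le-\frac{\eta_0}2 .
\]
Insert \eqref{shell} with exponent $k$ into \eqref{momineq} with exponent $k'$, using $\rho_1^2\lesssim\rho_1$ for the first shell. The sum over $R$ converges, and
\[
X_{k'}(I)\lesssim1+M_{k'}(0)+X_k(I)+X_k(I)^{4/3}.
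\]
Starting from \eqref{start}, we reach any prescribed exponent larger than $2$ in finitely many steps, none of which needs to land on $2$. All bounds are independent of $T'$. This proves Theorem~\ref{thm:mom}.

\smallskip
Finally, let $m>0$ and let $k>2$ be as in Theorem~\ref{thm:point}. Theorem~\ref{thm:mom} bounds $M_k$ on $[0,T)$ in terms of $B$, $k$, $K$, $T$ and $M_k(0)$. Theorem~\ref{thm:point} then bounds $\|f(t)\|_{L^\infty_m}$ on $[0,T)$, which proves Theorem~\ref{thm:main}.\hfill$\square$

\end{document}
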